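\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}[section]
\newtheorem{cor}[lem]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[lem]{Definition}
\newtheorem*{rem}{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\sm}{\smallsetminus}
\newcommand{\co}{\colon\thinspace}
\DeclareMathOperator{\lk}{lk}
\DeclareMathOperator{\Int}{int}
\DeclareMathOperator{\dist}{dist}

\title{Alexander Duality, Wild Knots and Isotopy}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that there are knots in the $3$--sphere which are not isotopic, that is, not homotopic through embeddings, to the unknot. This answers a question asked by Rolfsen in 1974. In fact there are continuum many isotopy classes of knots in $S^3$, and also of tori in $S^4$.

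The proof rests on a refinement of Alexander duality for twisted coefficients in a non-archimedean field. It shows that an isotopy preserves the cohomology classes of the complement which are \emph{bounded} near the knot, however large the holonomy along the knot may be.
\end{abstract}

\section{Introduction}\label{introduction}

Alexander duality holds for every compact subset of a sphere, no matter how wildly it is embedded. This makes it the basic tool for studying \emph{isotopy} in the sense of Milnor \cite{Milnor}, namely homotopy through topological embeddings. The track of an isotopy has a complement with the same homology as either of its ends. By Stallings' theorem \cite{Stallings}, the nilpotent quotients of a link group are therefore isotopy invariants. Krushkal and Teichner \cite{KT} showed that there is more to be had from this argument. They refined the duality to take gropes into account and combined it with Dwyer's theorem \cite{Dwyer}, obtaining invariance under a much weaker relation.

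For a \emph{knot}, by which we mean any topological embedding $S^1\to S^3$, these methods say nothing: all nilpotent quotients of the group are cyclic. The classical knot invariants are of no use either, since every PL knot is isotopic to the unknot by shrinking its knotted part to a point. In 1974 Rolfsen \cite{Rolfsen1} asked whether \emph{every} knot is isotopic to the unknot. We refine Alexander duality in a different direction and show that the answer is no.

\begin{thm}\label{knots}
There is a knot in $S^3$ which is not isotopic to any PL knot. Moreover, every smooth solid torus in $S^3$ contains continuum many such knots, all homotopic to its core, no two of which are isotopic in $S^3$.
\end{thm}

The closest earlier work is due to Melikhov. He found a link with more than one component which is not isotopic to a PL link \cite{Melikhov1}. In \cite{Melikhov2} he studied the \emph{Bing sling} \cite{Bing}, the candidate proposed by Rolfsen. He proved that it cannot be made PL by an isotopy which extends to an isotopy of a $2$--component link of linking number one, nor by an isotopy through knots which are intersections of nested solid tori. He also obtained versions of these results under weaker restrictions on the isotopy. In the other direction, Brin \cite{Brin} showed that a knot which is wild at every point may be isotopic to the unknot. Ancel \cite{Ancel}, building on a construction of Giffen, proved that every knot cobounds with the unknot a topologically embedded annulus in $S^3\times I$. Thus an invariant which proves Theorem~\ref{knots} has to distinguish an isotopy from a wild concordance.

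Our invariant is defined as follows. Let $Y$ be a compact neighborhood of a knot $K$, equipped with a map $\theta\co Y\to S^1$ which has degree one on $K$. Let $\F=\C((z))$ be the field of Laurent series. Each $\tau\in\F^*$ gives a local system $\cL_\tau$ on $Y\sm K$ whose holonomy along a loop $\gamma$ is
\[
(1+z)^{\lk(\gamma,K)}\cdot\tau^{\deg(\theta\circ\gamma)}.
\]
The holonomy \emph{around} the knot is $z$--adically close to $1$, whereas the holonomy \emph{along} it is arbitrary. A class in $H^1(Y\sm K;\cL_\tau)$ is \emph{bounded} if it has a representative whose values on small paths are bounded, see Section~\ref{facts}. The bounded classes form a subspace $\cB(K,Y;\tau)$.

\begin{thm}[Controlled Duality]\label{duality}
If $K_t$, $0\le t\le1$, is an isotopy in the interior of $Y$, then $\cB(K_0,Y;\tau)\cong\cB(K_1,Y;\tau)$ for every $\tau\in\F^*$.
\end{thm}

An isotopy in $S^3$ need not stay in $Y$, but by compactness it can be followed with finitely many changes of neighborhood. We show in Section~\ref{neighborhoodsection} that each change alters $\dim\cB$ by an amount which is bounded \emph{independently of $\tau$}. Hence the function $\tau\mapsto\dim\cB(K,Y;\tau)$, taken up to a bounded difference, is an isotopy invariant of $K$. For a PL knot this function is bounded.

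The simplest way to make $\cB$ large is to compose a pattern of winding number one with itself. If the Alexander polynomial of the pattern vanishes at $(1+z,\sigma)$, then its $j$--fold composition has at least $j$ independent classes at $\tau=\sigma$. Passing to the $k$--fold cover of the solid torus moves these classes to $\tau=\sigma^k$ and makes the pattern double back only over short distances. An infinite composition of such covers converges to a knot, and the function attached to this knot is unbounded. The details are in Section~\ref{compositionsection}.

The argument works in all dimensions, and in particular for tori in $4$--space.

\begin{thm}\label{tori}
For each $n\ge2$ there are continuum many pairwise non-isotopic topological embeddings $S^1\times S^{n-1}\to S^{n+2}$, none of which is isotopic to a PL embedding.
\end{thm}

Our examples are modelled on Bing's construction, except that each pattern is repeated many times. The repetitions are essential, and we do not decide whether the usual Bing sling is isotopic to the unknot. The plan of carrying auxiliary data along an isotopy and replacing it finitely many times comes from \cite{Melikhov2}, where the data is a second link component. Alexander modules were used to study PL isotopy of links in \cite{Rolfsen2}. The proof of Theorem~\ref{duality} combines a successive approximation in the spirit of Stallings' theorem with the small chain contractions of controlled topology, compare \cite{Quinn}. What is new is the use of a non-archimedean norm, which allows one to ignore the number of simplices in such a contraction, together with the use of dimensions in place of polynomials.

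\section{Preliminary facts about bounded classes}\label{facts}

In Sections~\ref{facts}--\ref{dualitysection} we fix a closed connected oriented $n$--manifold $X$ and a class $\xi\in H^1(X;\Z)$. We consider topological embeddings $K\co X\to S^d$, where $d=n+2$, and use the same letter for an embedding and its image. For knots, $X=S^1$ and $\xi$ is the generator. Theorem~\ref{duality} will be proved in this generality. We identify $S^1$ with $\R/\Z$, and write $B(y,r)$ for an open ball in the round metric on $S^d$.

\begin{defi}
A \emph{marked neighborhood} of $K$ is a compact smooth codimension zero submanifold $Y\subset S^d$ with $K\subset\Int Y$, together with a map $\theta\co Y\to S^1$ such that $\theta\circ K$ represents $\xi$.
\end{defi}

Since $S^1$ is an absolute neighborhood retract, marked neighborhoods exist. For the same reason, any two markings become homotopic on a sufficiently small neighborhood of $K$.

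Let $\cO=\C[[z]]\subset\F=\C((z))$. Give $\F$ the absolute value with $|z|=1/4$ and $|u|=1$ for all units $u$ of $\cO$. It is complete and satisfies $|u+v|\le\max(|u|,|v|)$. In particular, a linear combination with complex coefficients is never larger than the largest of the elements being combined.

Alexander duality provides a linking number $\lk(\,\cdot\,,K)\co H_1(S^d\sm K)\to\Z$. Let $\cA$ be the local system of free rank one $\cO$--modules on $S^d\sm K$ with holonomy $(1+z)^{\lk}$. Note that $\cA/z\cA$ is the constant system $\C$.

Given $\tau\in\F^*$, let $\cT$ be the local system of $\F$--lines on $S^1$ with holonomy $\tau$. Choose norms on its fibers such that every local flat section has continuous norm. For example, one can take these norms to be exponential functions of the coordinate on $S^1$. On $Y\sm K$ we put
\[
\cL_\tau:=\cA\otimes_{\cO}\theta^*\cT ,
\]
with the norm given by $\|\alpha\otimes e\|=\|e\|$ whenever $\alpha$ generates a fiber of $\cA$.

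Call an arc in $S^1$ \emph{short} if it has length less than $1/2$ and the norm of a flat section of $\cT$ varies over it by a factor of at most $2$. The intersection of two short arcs is connected. Fix $\rho>0$ such that $\theta$ maps every set $B(y,\rho)\cap Y$, $y\in Y$, into a short arc. This number depends on $\tau$.

A singular cochain $f$ with coefficients in $\cL_\tau$ assigns to each simplex $c$ a flat section $f(c)$ of $c^*\cL_\tau$. We measure the norm of $f(c)$ at the first vertex of $c$. For $0<\eta\le\rho$, call a simplex \emph{$\eta$--small} if its image has diameter less than $\eta$, and let
\[
\|f\|_\eta:=\sup\{\,\|f(c)\| : c \text{ is $\eta$--small}\,\}.
\]
We say that $f$ is \emph{bounded} if this is finite for some $\eta$. Since $Y$ is compact, it is equivalent to ask that $f$ be \emph{locally bounded}: every point of $Y$, including the points of $K$, has a neighborhood $W$ such that the values of $f$ on the simplices in $W\sm K$ are bounded. For a bounded $1$--cocycle, $\|f\|_\eta$ is finite for every $\eta\le\rho$. Indeed, a $\rho$--small path can be cut into arbitrarily small pieces, and the number of pieces does not enter the estimate.

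\begin{defi}
The subspace $\cB(K,Y;\tau)\subset H^1(Y\sm K;\cL_\tau)$ consists of the classes which are represented by bounded cocycles. We denote its dimension over $\F$ by $b(K,Y;\tau)\in\{0,1,\dots,\infty\}$.
\end{defi}

Two continuous norms on $\theta^*\cT$ have bounded ratio. Hence $b(K,Y;\tau)$ does not depend on the norm, and it depends on $\theta$ only through its homotopy class.

For fixed $\eta\le\rho$, let $C_b^*(Y\sm K)$ be the space of cochains which are defined on the $\eta$--small simplices and have finite norm. It is a cochain complex because $\|\delta f\|_\eta\le2\|f\|_\eta$. Write $H^*_b(Y\sm K)$ for its cohomology.

\begin{lem}\label{comparison}
The natural map from $H^1_b(Y\sm K)$ to $H^1(Y\sm K;\cL_\tau)$ is injective, with image $\cB(K,Y;\tau)$.
\end{lem}

\begin{proof}
Small simplices compute cohomology, and a $1$--cocycle on small simplices extends to all paths by subdivision. This identifies the image.

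For injectivity it suffices to show that a $0$--cochain $g$ is bounded if $\delta g$ is. Cover $Y$ by finitely many connected open sets $W$ of diameter less than $\eta$. As $K$ has codimension two, each $W\sm K$ is path connected. So any point $x\in W\sm K$ is joined to a fixed point $x_W\in W\sm K$ by an $\eta$--small path, and
\[
\|g(x)\|\le2\max\big(\|g(x_W)\|,\|\delta g\|_\eta\big).\qedhere
\]
\end{proof}

\section{The Neighborhood Lemma}\label{neighborhoodsection}

We first check that boundedness is a condition near $K$ only.

\begin{lem}\label{local}
Let $Y'\subset\Int Y$ be a smaller marked neighborhood, with the restricted marking. A class in $H^1(Y\sm K;\cL_\tau)$ is bounded if and only if its restriction to $Y'\sm K$ is bounded.
\end{lem}

\begin{proof}
Suppose the restriction is bounded. Then the class has a representative $f$ which is bounded on $Y'\sm K$. Choose an open neighborhood $U$ of $K$ whose closure lies in $\Int Y'$. Cover $Y\sm U$ by finitely many compact sets $C_i$, each contained in a contractible open subset $W_i$ of $Y\sm K$, and write $f=\delta g_i$ on $W_i$. Define a $0$--cochain $g$ as follows. For $x\in U\sm K$ let $g(x)=0$. For any other $x$, choose $i$ with $x\in C_i$ and let $g(x)=g_i(x)$.

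We claim that $f-\delta g$ is locally bounded. On $U$ it equals $f$. Near a point $y\in C_i$ it equals $\delta(g_i-g)$, so it is enough to bound $g_i-g$ there. At each point close to $y$ there are two possibilities. The first is that $g_i-g$ agrees with one of the finitely many flat sections $g_i-g_j$ with $y\in C_j$, and these are bounded near $y$. The second is that it agrees with $g_i$. This occurs arbitrarily close to $y$ only if $y$ is in the closure of $U$. In that case $\delta g_i=f$ is bounded near $y$, and hence so is $g_i$. This proves the claim. The converse is clear.
\end{proof}

Write $b\sim b'$ for two functions $\F^*\to\{0,1,\dots,\infty\}$ if there is a finite constant $C$ such that $b\le b'+C$ and $b'\le b+C$.

\begin{lem}[Neighborhood Lemma]\label{neighborhood}
For any two marked neighborhoods $Y$ and $Y'$ of $K$ one has $b(K,Y;\,\cdot\,)\sim b(K,Y';\,\cdot\,)$. If $K$ is a PL embedding, then these functions are bounded.
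\end{lem}

\begin{proof}
By comparing both neighborhoods with a third, we may assume that $Y'\subset\Int Y$ and that $Y'$ has the restricted marking. Let $Z=Y\sm\Int Y'$, and let $C$ be the number of simplices in a triangulation of this compact manifold. Excision gives an exact sequence with coefficients in $\cL_\tau$,
\[
H^1(Z,\partial Y')\longrightarrow H^1(Y\sm K)\longrightarrow H^1(Y'\sm K)\longrightarrow H^2(Z,\partial Y').
\]
The outer terms have dimension at most $C$ for every $\tau$. By Lemma~\ref{local}, $\cB(K,Y;\tau)$ is the full preimage of $\cB(K,Y';\tau)$. So the restriction map between these two spaces has kernel and cokernel of dimension at most $C$.

If $K$ is PL, then $Y\sm K$ deformation retracts to a compact manifold, namely the complement of an open regular neighborhood of $K$. The dimension of $H^1(Y\sm K;\cL_\tau)$ is at most the total number of generators of the fundamental groups of its components.
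\end{proof}

\section{Controlled Duality}\label{dualitysection}

In this section we prove Theorem~\ref{duality}. Let $K_t\co X\to\Int Y$, $0\le t\le1$, be an isotopy. For a subinterval $I=[t_0,t_1]$ consider the track and its complement,
\[
T:=\{(K_t(x),t): x\in X,\ t\in I\},\qquad N:=(Y\times I)\sm T .
\]
We identify $T$ with $X\times I$. Let $N_0$ and $N_1$ be the parts of $N$ at times $t_0$ and $t_1$. All sizes in $N$ will be measured after projecting to $Y$. In particular, $N(y,r)$ and $N_0(y,r)$ denote the parts of $N$ and $N_0$ which lie over $B(y,r)$.

The following lemma is the only place where we use that $T$ is the track of an isotopy.

\begin{lem}[Local Alexander duality]\label{acyclic}
For every $R>0$ there are $r\in(0,R)$ and $\epsilon>0$ with the following property. If $I$ has length less than $\epsilon$, then for all $y\in Y$ the inclusion induces the zero map
\[
H_*\big(N(y,r),N_0(y,r);\C\big)\longrightarrow H_*\big(N(y,R),N_0(y,R);\C\big).
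\]
The same holds with $N_1$ in place of $N_0$.
\end{lem}

\begin{proof}
We may decrease $R$ so that the $2R$--neighborhood of every $K_t$ lies in $\Int Y$. Fix a metric on $X$. By uniform continuity there is $\beta>0$ such that
\[
\dist(x,x')<\beta,\ \ |t-t'|<\beta\quad\Longrightarrow\quad\dist(K_t(x),K_{t'}(x'))<R/2 .
\]
Since each $K_t$ is injective and $X\times[0,1]$ is compact, there are positive numbers $r<R/2$ and $\epsilon<\beta$ such that
\[
\dist(K_t(x),K_{t'}(x'))<2r,\ \ |t-t'|<\epsilon\quad\Longrightarrow\quad\dist(x,x')<\beta .
\]

If $B(y,r)\times I$ misses $T$, then $N(y,r)=N_0(y,r)\times I$ and the source of our map is zero. Otherwise choose $x$ with $K_t(x)\in B(y,r)$ for some $t\in I$, and let $J\subset X$ be the open $\beta$--ball about $x$. Then $B(y,R)\subset\Int Y$, and
\begin{equation}\label{sandwich}
T\cap(B(y,r)\times I)\ \subset\ J\times I\ \subset\ T\cap(B(y,R)\times I).
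\end{equation}

For an open set $B\subset S^d$, the space $P=(B\times I)\sm T$ is an oriented $(d+1)$--manifold. Its boundary consists of the parts $P_0$ and $P_1$ at times $t_0$ and $t_1$. The product of a locally compact space with a half-open interval has no compactly supported cohomology. Poincar\'e--Lefschetz duality and the exact sequence of a closed subset of $B\times[t_0,t_1)$ therefore give
\[
H_j(P,P_0)\ \cong\ H_c^{d+1-j}(P\sm P_1)\ \cong\ H_c^{d-j}\big(T\cap(B\times[t_0,t_1))\big).
\]
These isomorphisms are natural for inclusions of open sets $B$, which act on $H^*_c$ by extension by zero. By \eqref{sandwich}, the map in question factors through $H^*_c(J\times[t_0,t_1))=0$. The argument for $N_1$ is symmetric.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{duality}]
Fix $\tau$, and let $\rho$ be as in Section~\ref{facts}. Put $\rho_3=\rho$. Three applications of Lemma~\ref{acyclic} give numbers $\rho_3>\rho_2>\rho_1>\rho_0>0$ and $\epsilon>0$ such that its conclusion holds for $(r,R)=(2\rho_i,\rho_{i+1})$, $i=0,1,2$. It suffices to prove the theorem for the restriction of the isotopy to an interval $I$ of length less than $\epsilon$. From now on \emph{small} means $\rho_0$--small, and $\|\cdot\|$ means $\|\cdot\|_{\rho_0}$.

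The linking number with $T$ restricts at each time $t$ to the linking number with $K_t$. So $\cA$, $\cL_\tau$ and the norm are defined on all of $N$. We obtain complexes $C^*_b(N)$ and $C^*_b(N,N_0)$ of bounded cochains on small simplices. We will show that
\begin{equation}\label{vanishing}
H^1_b(N,N_0)=H^2_b(N,N_0)=0 .
\end{equation}
There are three steps.

\medskip
\emph{Step 1: an untwisted contraction.}\ \ Let $C_*$ be the complex of small singular chains of $(N,N_0)$ with constant coefficients $\C$. For a small simplex $c$, let $y_c\in Y$ be the projection of its first vertex. We construct linear maps $s\co C_i\to C_{i+1}$, $i=0,1,2$, such that for every small $i$--simplex $c$ not contained in $N_0$,
\begin{equation}\label{contraction}
c=\partial sc+s\partial c,\qquad\text{and $sc$ lies over } B(y_c,\rho_{i+1}).
\end{equation}
Suppose that $s$ has been defined in degrees less than $i$. Then $c-s\partial c$ is a relative cycle lying over $B(y_c,\rho_0+\rho_i)\subset B(y_c,2\rho_i)$. By Lemma~\ref{acyclic} it bounds a relative chain over $B(y_c,\rho_{i+1})$. Since small chains compute the homology of the part of $(N,N_0)$ over this ball, the bounding chain may be taken to be small. Call it $sc$.

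\medskip
\emph{Step 2: an approximate twisted contraction.}\ \ Fix a trivialization of $\cA/z\cA$. For every simplex $c$ in $N$ choose a flat section $\alpha_c$ of $c^*\cA$ which reduces to $1$ modulo $z$. Given $y\in Y$, let $e$ be a nonzero flat section of $\cT$ over a short arc containing $\theta(B(y,\rho)\cap Y)$. On the simplices over $B(y,\rho)$, a twisted cochain $f$ can be written as
\[
f(c)=f_e(c)\cdot\alpha_c\otimes e ,
\]
where $f_e$ is an ordinary $\F$--valued cochain. We extend $f_e$ linearly to chains. The restriction of $\alpha_c$ to a face $c'$ differs from $\alpha_{c'}$ by a factor in $1+z\cO$. Hence the twisted and untwisted coboundaries nearly agree:
\begin{equation}\label{error}
\big|(\delta f)_e(c)-f_e(\partial c)\big|\ \le\ \tfrac14\max_{c'}|f_e(c')| ,
\end{equation}
the maximum being taken over the faces of $c$.

For $f\in C^i_b(N,N_0)$, $i=1,2$, define a relative cochain $Sf$ of degree $i-1$ by
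\[
(Sf)_e(c):=f_e(sc).
\]
Here one may use any ball $B(y,\rho)$ over which both $c$ and $sc$ lie. The choices do not matter, since two sections $e$ differ by a constant factor on the intersection of their arcs. The chain $sc$ has complex coefficients, so $\|Sf\|\le2\|f\|$, however many simplices $sc$ contains.

Now let $f$ be a cocycle and $c$ a small $i$--simplex not contained in $N_0$. Take $y=y_c$, so that all chains in \eqref{contraction} lie over $B(y,\rho)$. Let $M$ be the supremum of $|f_e|$ on the small simplices over this ball. Then $M\cdot\|e(\theta(y))\|\le2\|f\|$. By \eqref{contraction},
\[
f_e(c)=f_e(\partial sc)+(Sf)_e(\partial c).
\]
Since $\delta f=0$, inequality \eqref{error} shows that the first term on the right has absolute value at most $M/4$. Applied to $Sf$, it shows that the second term differs from $(\delta Sf)_e(c)$ by at most $M/4$. Thus $|(f-\delta Sf)_e(c)|\le M/4$, and therefore
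\[
\|f-\delta Sf\|\le\tfrac12\|f\| .
\]

\medskip
\emph{Step 3: iteration.}\ \ Put $f_0=f$ and $f_{j+1}=f_j-\delta Sf_j$. These are relative cocycles with $\|f_j\|\le2^{-j}\|f\|$. Since $\F$ is complete, the series $g=\sum_jSf_j$ converges in $C_b^{i-1}(N,N_0)$, and $\delta g=f$. This proves \eqref{vanishing}.

\medskip
Bounded cochains on $N_0$ can be extended by zero, so the sequence
\[
0\longrightarrow C_b^*(N,N_0)\longrightarrow C_b^*(N)\longrightarrow C_b^*(N_0)\longrightarrow0
\]
is exact. By \eqref{vanishing}, restriction gives an isomorphism $H^1_b(N)\cong H^1_b(N_0)$. The same argument gives $H^1_b(N)\cong H^1_b(N_1)$. Finally, Lemma~\ref{comparison} identifies $H^1_b(N_0)$ and $H^1_b(N_1)$ with $\cB(K_{t_0},Y;\tau)$ and $\cB(K_{t_1},Y;\tau)$.
\end{proof}

Together with the Neighborhood Lemma this yields our invariant.

\begin{cor}\label{invariant}
Let $K,K'\co X\to S^d$ be isotopic embeddings, with marked neighborhoods $Y$ and $Y'$. Then $b(K,Y;\,\cdot\,)\sim b(K',Y';\,\cdot\,)$. In particular, if $K$ is isotopic to a PL embedding, then $b(K,Y;\,\cdot\,)$ is bounded.
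\end{cor}

\begin{proof}
Let $K_t$ be the isotopy. A marked neighborhood of $K_t$ is also one of $K_{t'}$ for all $t'$ close to $t$. Hence there are $0=t_0<\dots<t_m=1$ and $Y_1,\dots,Y_m$ such that $Y_i$ is a marked neighborhood of $K_t$ for $t_{i-1}\le t\le t_i$. These choices do not involve $\tau$. Theorem~\ref{duality} and Lemma~\ref{neighborhood} give
\[
b(K_{t_{i-1}},Y_i;\,\cdot\,)=b(K_{t_i},Y_i;\,\cdot\,)\sim b(K_{t_i},Y_{i+1};\,\cdot\,),\qquad i=1,\dots,m,
\]
where $Y_{m+1}:=Y'$. Lemma~\ref{neighborhood} also compares $Y$ with $Y_1$, and it implies the last statement.
\end{proof}

\begin{rem}
The time interval has been subdivided twice. The subdivision in the proof of Theorem~\ref{duality} depends on $\tau$ but causes no error. The one in the proof of Corollary~\ref{invariant} causes an error at each step but does not depend on $\tau$.
\end{rem}

\section{The Composition Lemma}\label{compositionsection}

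Let $V=S^1\times D^2$, with meridian $\mu$ and longitude $\lambda$ on its boundary. By a \emph{pattern} we mean a smooth embedding $\phi\co V\to\Int V$ such that $\phi(\mu)$ and $\phi(\lambda)$ are homologous to $\mu$ and $\lambda$ in the \emph{shell} $V\sm\Int\phi(V)$. Thus $\phi$ is a suitably framed tubular neighborhood of a curve of winding number one. The classes $\mu$ and $\lambda$ form a basis for the first homology of the shell. We denote by $\cL_\tau$ the local system on the shell with holonomy $\mu\mapsto1+z$ and $\lambda\mapsto\tau$.

Since $1+z\neq1$, the boundary tori of a shell have no cohomology with coefficients in $\cL_\tau$. The same is true for the whole shell of the \emph{radial} pattern $\kappa_r(s,w)=(s,rw)$, $0<r<1$.

To get an interesting pattern, take the two-bridge link of type $(14,3)$. Its components are unknotted, and its group has the standard presentation \cite[Chapter~12]{BZ}
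\[
\langle x,y\mid xw=wx\rangle,\qquad w=yxyx\cdot y^{-1}x^{-1}y^{-1}x^{-1}y^{-1}\cdot xyxy .
\]
Here $x$ and $y$ are meridians, and the $i$-th letter of $w$ has exponent $(-1)^{\lfloor3i/14\rfloor}$. The linking number is the exponent sum of $y$ in $w$, which is $1$. Identify $V$ with the exterior of the second component so that $\lambda$ is its meridian. The first component then determines a pattern $\phi$. Its shell $E$ is the exterior of the link, and $x=\mu$, $y=\lambda$ in $H_1(E)$. The Alexander polynomial is the abelianized Fox derivative
\[
\Delta(x,y)=\frac{\partial w}{\partial y}=x(1-x)\,y+(1-x+x^2)+(x-1)\,y^{-1}.
\]
Substituting $x=1+z$, we get
\[
y\cdot\Delta(1+z,y)=-z(1+z)\,y^2+(1+z+z^2)\,y+z .
\]
By Hensel's lemma this quadratic has a root $\sigma'\in z\cO$. The product of its roots is a unit of $\cO$, so the other root $\sigma\in\F$ satisfies
\[
|\sigma|>1>|\sigma'| .
\]

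For $k\ge1$ we define a pattern $\phi_k$ as follows. Lift $\phi$ to the universal cover $\R\times D^2$, pass to the quotient $(\R/k\Z)\times D^2$, and rescale this to $V$. The shell $E_k$ of $\phi_k$ is a $k$--fold cyclic cover of $E$. On first homology the projection sends $(\mu,\lambda)$ to $(\mu,k\lambda)$. In particular it is injective, which shows that $\phi_k$ is again framed correctly. The lift of $\phi$ changes the $\R$--coordinate by at most some constant $A$. Hence $\phi_k$ changes the $S^1$--coordinate by at most $A/k$.

\begin{lem}\label{shell}
For $j,k\ge1$, the dimension of $H^1(E_j;\cL_{\sigma^k})$ is $1$ if $j=k$, and $0$ otherwise.
\end{lem}

\begin{proof}
We may extend scalars to an algebraic closure of $\F$. First consider $H^1(E;\cL_\nu)$ for any $\nu\neq0$. Since $1+z\ne1$, each class is represented by a unique crossed homomorphism $f$ with $f(x)=0$. The relation $xw=wx$ then reads
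\[
z\cdot\Delta(1+z,\nu)\cdot f(y)=0 .
\]
So $H^1(E;\cL_\nu)$ has dimension $1$ for $\nu\in\{\sigma,\sigma'\}$, and vanishes otherwise.

The direct image of $\cL_\tau$ under $E_j\to E$ is the sum of the $\cL_\nu$ with $\nu^j=\tau$. The required dimension is therefore the number of $\nu\in\{\sigma,\sigma'\}$ with $\nu^j=\sigma^k$. Comparing absolute values shows that this equation holds only for $\nu=\sigma$ and $j=k$.
\end{proof}

Now identify $V$ with any smooth solid torus in $S^3$, in such a way that $\mu$ and $\lambda$ have linking numbers $1$ and $0$ with the core. Mark $V$ by the projection to $S^1$. In the Link Composition Lemma of \cite{KT}, the first non-vanishing Milnor invariants multiply under composition. Our invariant adds, and it continues to do so for infinite compositions.

\begin{lem}[Composition Lemma]\label{composition}
Let $\psi_1,\psi_2,\dots$ be a sequence of patterns, each of which is radial or one of the $\phi_k$. Assume that each $\phi_k$ occurs a finite number $m(k)$ of times, and put $V_i=\psi_1\circ\dots\circ\psi_i(V)$. Suppose that $\bigcap_iV_i$ is the image of a knot $K$ which is homotopic in $V$ to the core. Then
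\[
b(K,V;\sigma^k)=m(k)\qquad\text{for all }k\ge1 .
\]
Moreover, every class in $H^1(V\sm K;\cL_{\sigma^k})$ vanishes on $V_i\sm K$ for large $i$.
\end{lem}

\begin{proof}
The space $V\sm K$ is the union of copies of the shells of the $\psi_i$, glued along the tori $\partial V_i$. On $\partial V$, the local system $\cL_{\sigma^k}$ of Section~\ref{facts} has holonomy $\mu\mapsto1+z$ and $\lambda\mapsto\sigma^k$. By the definition of a pattern, the same is then true on every shell.

The tori have no cohomology, so by Mayer--Vietoris the cohomology of $V\sm\Int V_i$ is the direct sum of the cohomology of the first $i$ shells. Passing to the inverse limit, $H^1(V\sm K;\cL_{\sigma^k})$ is the product of the groups $H^1$ of all the shells. By Lemma~\ref{shell} it has dimension $m(k)$.

The same calculation gives $H^1(V_i\sm K;\cL_{\sigma^k})=0$ once $i$ is beyond the last occurrence of $\phi_k$. Hence all classes are bounded, by Lemma~\ref{local}.
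\end{proof}

\begin{proof}[Proof of Theorem~\ref{knots}]
We will choose integers $k_1<k_2<\cdots$ and radii $r_1,r_2,\dots$. For a set $Q$ of positive integers, let $m_j=j$ if $j\in Q$, and $m_j=0$ otherwise. Define embeddings of $V$ in itself, and their core curves, by
\[
\Phi^Q_0=\mathrm{id},\qquad\Phi^Q_j=\Phi^Q_{j-1}\circ\kappa_{r_j}\circ(\phi_{k_j})^{m_j},\qquad\gamma^Q_j(s)=\Phi^Q_j(s,0).
\]

Suppose the first $j-1$ choices have been made. As $Q$ varies, there are only finitely many maps $\Phi^Q_{j-1}$. Starting from $\epsilon_0=1$, we can therefore pick $0<\epsilon_j\le\epsilon_{j-1}/2$ such that for all $Q$,
\begin{equation}\label{separate}
\dist(s,s')\ge1/j\quad\Longrightarrow\quad\dist\big(\gamma^Q_{j-1}(s),\gamma^Q_{j-1}(s')\big)>5\epsilon_j .
\end{equation}
For $m\le j$, the point $\kappa_r\circ(\phi_k)^m(s,w)$ differs from $(s,0)$ by at most $jA/k$ in the first coordinate, and by at most $r$ in the second. By uniform continuity we can choose $k_j$ so large and $r_j$ so small that for all $Q$ and all $(s,w)\in V$,
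\begin{equation}\label{close}
\dist\big(\Phi^Q_j(s,w),\gamma^Q_{j-1}(s)\big)<\epsilon_j .
\end{equation}

By \eqref{close} the curves $\gamma^Q_j$ converge uniformly to a map $K_Q\co S^1\to\Int V$, which is within $2\epsilon_j$ of $\gamma^Q_{j-1}$ and is homotopic to the core. By \eqref{separate} this map is injective, so it is a knot. It lies in each of the nested solid tori $\Phi^Q_j(V)$, and $\Phi^Q_j(V)$ lies within $3\epsilon_j$ of it. Hence $K_Q$ is the intersection of these solid tori. The Composition Lemma now gives
\begin{equation}\label{values}
b(K_Q,V;\sigma^{k_j})=
\begin{cases}
j&\text{if }j\in Q,\\
0&\text{if }j\notin Q.
\end{cases}
\end{equation}

If $Q$ is infinite, these values are unbounded, and by Corollary~\ref{invariant} the knot $K_Q$ is not isotopic to a PL knot. By the same corollary, if $K_Q$ and $K_{Q'}$ are isotopic, then $Q$ and $Q'$ differ by a finite set. There are continuum many infinite sets of positive integers no two of which differ by a finite set, and this proves the theorem.
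\end{proof}

\begin{proof}[Proof of Theorem~\ref{tori}]
Write $S^{n+2}=(D^3\times S^{n-1})\cup(S^2\times D^n)$, and take $V$ in the interior of $D^3$. Consider the embeddings $K_Q\times\mathrm{id}$ of $X=S^1\times S^{n-1}$. Let $\xi$ be the class given by the first factor, and use the marked neighborhood $V\times S^{n-1}$.

With a suitable orientation of $X$, the local system $\cL_\tau$ on $(V\sm K_Q)\times S^{n-1}$ is pulled back from $V\sm K_Q$. For $n=2$ this uses the fact that a circle $\{p\}\times S^1$ with $p\in\partial D^3$ bounds a disk in the complement. Since $H^0(V\sm K_Q;\cL_\tau)=0$, the K\"unneth formula shows that the projection induces an isomorphism on $H^1$. For $\tau=\sigma^{k_j}$, Lemma~\ref{composition} shows that every class vanishes near $K_Q\times S^{n-1}$, so it is bounded by Lemma~\ref{local}. Thus \eqref{values} also holds for $K_Q\times\mathrm{id}$, and Corollary~\ref{invariant} applies as before.
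\end{proof}

\begin{rem}
If no $\phi_k$ is used more than once, then the numbers in the Composition Lemma are at most $1$ and give no obstruction. This is the reason why our argument does not apply to slings in which the covering degree increases at every stage.
\end{rem}

\end{document}
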